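# Domino shuffling carries a single Gaussian free field: a proof of the Borodin–Ferrari conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin and Ferrari proved that the height fluctuations of their (2+1)-dimensional growth model converge to the Gaussian free field along space-like surfaces. They conjectured that the same correlation formula holds at arbitrary space-time points on distinct characteristics. We prove this conjecture with a polynomial rate, together with its analogue for domino shuffling of the Aztec diamond. Consequently, all sections of the shuffling process transversal to the characteristics carry the same Gaussian free field. The proof passes from space-like to time-like correlations by means of the FKG inequality.

## 1. Introduction

### The model

Let $0<p<1$ and $q=1-p$. At each time $t\in p\mathbb Z_{\ge0}$ we have partitions $\lambda^1(t),\lambda^2(t),\dots$. The partition $\lambda^n$ has at most $n$ parts, and $\lambda^n_i\ge\lambda^{n-1}_i\ge\lambda^n_{i+1}$. All partitions are initially empty. They are updated in order of increasing $n$ by

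$$\lambda_i^n(t+p)=\min\Big\{\max\{\lambda_i^n(t)+\xi_{i,n,t},\ \lambda_i^{n-1}(t+p)\},\ \lambda_{i-1}^{n-1}(t+p)\Big\}.\tag{1}$$

Here the $\xi_{i,n,t}$ are independent Bernoulli($p$) variables, $\lambda_n^{n-1}=0$ and $\lambda_0^{n-1}=\infty$. The *row* $z=(n,t)$ carries the partition $\lambda_z=\lambda^n(t)$, with particles at $x_i=\lambda^n_i(t)+n-i$.

Two cases are of particular interest.

- For $p=1/2$ this is domino shuffling [EKLP]. The row $(n,t)$ is the $n$th line of particles of the Aztec diamond of order $n+2t-1$ [No]. Other values of $p$ give biased shuffling [BF2].
- As $p\to0$, the coins become rate-one Poisson clocks and we obtain the continuous-time model of Borodin and Ferrari [BF]. We call this the case $p=0$.

For a point $y=(x,n,t)$ with $x\in\mathbb Z$, put

$$h(y)=\#\{i:x_i\ge x\},\qquad H(y)=h(y)-\mathbb Eh(y).$$

The *liquid cone* consists of the points for which $x=t+qn+2\sqrt{qnt}\cos\theta$ with $\theta\in(0,\pi)$. For $p=1/2$ it is the cone swept out by the arctic circles. Define

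$$r(z)=\sqrt{qn/t},\qquad \Omega(y)=r(z)e^{i(\pi-\theta)},\qquad G(\Omega,\Omega')=\frac1{2\pi^2}\log\left|\frac{\Omega-\overline{\Omega'}}{\Omega-\Omega'}\right|.$$

Thus $\Omega$ lies in the upper half-plane $\mathbb H$, and $|1-\Omega|^2=x/t$. The fibres of $\Omega$ are the rays from the origin, which are the characteristics of the growth process.

### Previous results

For $p=0$, Borodin and Ferrari [BF, Theorem 1.3] proved that $\mathbb E\prod_iH(y_i)$ converges to the Wick sum with covariance $G$, provided that

$$t_1\le\dots\le t_N\quad\text{and}\quad n_1\ge\dots\ge n_N.$$

This *space-like* ordering is the range in which their determinantal formulas hold. Their Conjecture 1.4, posed in 2008, states that the ordering is unnecessary when the $\Omega(y_i)$ are distinct. It expresses *slow decorrelation* along characteristics.

Slow decorrelation is known in 1+1 dimensions [CFP]. In 2+1 dimensions, time-like covariances were obtained after first passing to a Gaussian limit of the $q$-Whittaker dynamics [BCT, BCF], and decorrelation estimates are known for the regularized anisotropic KPZ equation [CET]. Results for the discrete dynamics include hydrodynamic limits [Z] and logarithmic bounds on stationary fluctuations [T, CT]. For a single Aztec diamond, convergence to the Gaussian free field is proved in [BG].

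Nordenstam and Young [NY] related their half-hexagon to a slanted section of a shuffling process. They proposed studying other space-time sections, in particular the conic sections of the liquid cone. To my knowledge, the conjecture has remained open even for $N=2$, as has the problem of fluctuations on general sections.

### New results

Fix $p_0<1$, $\Lambda>1$ and a compact set $\mathcal K\subset\mathbb H$. Call a point *admissible* if $L/\Lambda\le t\le\Lambda L$ and $\Omega(y)\in\mathcal K$. Call a row admissible if it contains such a point. All estimates are uniform in $p\in[0,p_0]$.

**Theorem 1.** For every $N$ there are $c,C>0$ with the following property. If $y_1,\dots,y_N$ are admissible and $|\Omega(y_i)-\Omega(y_j)|\ge L^{-c}$ for $i\ne j$, then

$$\Big|\mathbb E\prod_{i=1}^NH(y_i)-\sum_{\text{pairings}}\ \prod_{\{i,j\}}G(\Omega(y_i),\Omega(y_j))\Big|\le CL^{-c}.$$

The sum is zero for odd $N$. The case $p=0$ proves Conjecture 1.4 of [BF], where the field is normalized as $\sqrt\pi H$.

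On a common ray, the fluctuations are themselves transported. Let $X_f(z)$ be the centered version of $\sum_i f\big((x_i-t-qn)/\sqrt{qnt}\big)$. Write $z\sim z'$ if $r(z)-r(z')=O(1/L)$.

**Theorem 2.** There is $c>0$ such that the following hold for large $L$.

(a) If $z\sim z'$ are admissible and $f\in C_c^\infty(\mathbb R)$, then $\|X_f(z)-X_f(z')\|_2\le C_fL^{-c}$.

(b) If $y,y'$ are admissible and $\Omega(y)-\Omega(y')=O(1/L)$, then the correlation coefficient of $h(y)$ and $h(y')$ is at least $c$.

**Corollary 3.** Fix $p$. Let $\mu$ be a finite signed measure with compact support in the liquid cone. Suppose that, for some $\gamma>0$, we have $|\mu|(\Omega^{-1}(B))\le C\varepsilon^\gamma$ for every disc $B$ of radius $\varepsilon$. Then $\int H(Ly)\,d\mu(y)$, with $Ly$ rounded to the lattice, converges in law to a centered Gaussian variable with variance

$$\iint G(\Omega(y),\Omega(y'))\,d\mu(y)\,d\mu(y').$$

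The convergence is joint for finitely many such measures.

The corollary applies to bounded densities on compact pieces of smooth curves and surfaces transversal to the rays. This includes every planar section of the cone that misses its apex.

I do not determine the exact covariance of two points on the same ray, or the finer Edwards–Wilkinson behaviour expected around a ray.

### Idea of the proof

Let $S_z=|\lambda_z|-nt$. Consider a box in the $(n,t)$-plane with earliest corner $w$ and adjacent corners $u,v$. The dynamics is monotone, so for an increasing future observable $F$ the FKG inequality gives

$$\operatorname{Cov}(F,S_w)\ge\operatorname{Cov}\big(F,\mathbb E[S_w\mid\lambda_u,\lambda_v]\big).$$

The conditional expectation involves only space-like data, and Section 4 shows that it is almost linear in $S_u,S_v$. Iterating the inequality produces a random walk whose drift is the characteristic direction. This forces the correlation of $S$ along a ray to tend to one. Further uses of FKG transfer the conclusion to all Fourier modes (Section 5), and then to individual heights (Sections 6 and 7).

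**Conventions.** We work with $0<p\le p_0$ and obtain constants independent of $p$. The case $p=0$ follows by letting $p\to0$ at fixed $L$, since only finitely many particles are involved and $0\le h\le n$. We take $L$ large, and enlarge $\Lambda$ and $\mathcal K$ finitely many times without comment. In all estimates, rows are admissible.

## 2. Exact structure

### Space-like paths

A *space-like path* is a sequence of rows with steps $(n,t)\to(n-1,t)$ or $(n,t)\to(n,t+p)$. Write $u\preceq v$ if such a path leads from $u$ to $v$.

We use the following result of [BF, Section 2]. The partition $\lambda_z$ has law

$$\pi_z(\lambda)=q^{nt/p}(p/q)^{|\lambda|}s_\lambda(1^n)s_{\lambda'}(1^{t/p}).$$

Along any space-like path the partitions form a Markov chain. The transition probabilities from $\lambda$ to $\nu$ for the two kinds of step are

$$\mathbf 1_{\{\lambda/\nu\text{ horizontal strip}\}}\frac{s_\nu(1^{n-1})}{s_\lambda(1^n)},\qquad \mathbf 1_{\{\nu/\lambda\text{ vertical strip}\}}\,q^n(p/q)^{|\nu/\lambda|}\frac{s_\nu(1^n)}{s_\lambda(1^n)}.\tag{2}$$

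By Pieri's rule, the number of boxes gained in a time step is $\mathrm{Bin}(n,p)$, independently of the earlier states on the path. The number lost in a level step is $\mathrm{Bin}(t/p,p)$, independently of the later states. In particular $|\lambda_z|\sim\mathrm{Bin}(nt/p,p)$, and $S_z$ is centered.

### An orthonormal basis

Put $M=n+t/p-1$. Let $\mathrm b_p$ be the $\mathrm{Bin}(M,p)$ mass function, and let $\mathrm{Van}$ denote the Vandermonde product. The particles of a row form the Krawtchouk ensemble [J]:

$$\pi_z\propto\mathrm{Van}(x)^2\prod_i\mathrm b_p(x_i).$$

Let $K_0,\dots,K_M$ be the orthonormal polynomials for $\mathrm b_p$ with positive leading coefficients, and let $\varphi_j=K_j\sqrt{\mathrm b_p}$. In this basis, multiplication by $x$ is the symmetric tridiagonal matrix $J$ with

$$J_{jj}=pM+(q-p)j,\qquad J_{n+\kappa-1,\,n+\kappa}=\sqrt{q(n+\kappa)(t-p\kappa)}.\tag{3}$$

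Let $I_z$ be the set of partitions with at most $n$ parts, each at most $t/p$. The functions

$$P_\alpha^z=\frac{\det[K_{\alpha_i+n-i}(x_j)]}{\det[K_{n-i}(x_j)]},\qquad\alpha\in I_z,$$

form an orthonormal basis of $L^2(\pi_z)$. Set $P^z_\alpha=0$ for other $\alpha$. If $P^z_\alpha$ is identified with $e_{\alpha_1+n-1}\wedge\dots\wedge e_{\alpha_n}$, then multiplication by $\sum_if(x_i)$ is the sum of the actions of $f(J)$ on the $n$ factors.

Below, $\kappa$ denotes the content of a box, that is, its column index minus its row index.

**Lemma 4.** If $u\preceq v$, then $\mathbb E[P_\alpha^uP_\beta^v]=\delta_{\alpha\beta}\,\sigma_\alpha(u,v)$, where

$$\sigma_\alpha(u,v)=\prod_{\square\in\alpha}\sqrt{\frac{(n_v+\kappa)(t_u-p\kappa)}{(n_u+\kappa)(t_v-p\kappa)}}\tag{4}$$

for $\alpha\in I_u\cap I_v$, and $\sigma_\alpha(u,v)=0$ otherwise.

*Proof.* For small distinct $\epsilon_1,\dots,\epsilon_n$, put $p_i=p(1+\epsilon_i)$, $q_i=1-p_i$ and

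$$\mathcal L^z(\lambda)=\prod_i(q_i/q)^{t/p}\cdot\frac{s_\lambda\big(\frac{p_1q}{q_1p},\dots,\frac{p_nq}{q_np}\big)}{s_\lambda(1^n)}.$$

By the dual Cauchy identity, $\mathcal L^z\pi_z$ is a probability measure. It is proportional to $\mathrm{Van}(x)\det[\mathrm b_{p_i}(x_j)]$. The mean of $K_j$ under $\mathrm b_{p_i}$ is $\binom Mj^{1/2}(p/q)^{j/2}\epsilon_i^j$. Hence the Cauchy–Binet formula gives

$$\mathcal L^z=\sum_{\alpha\in I_z}s_\alpha(\epsilon)\prod_{\square\in\alpha}\sqrt{\frac{t-p\kappa}{q(n+\kappa)}}\;P_\alpha^z.$$

By (2) and the branching and Pieri rules, $\mathbb E[\mathcal L^v\mid\lambda_u]=\mathcal L^u$, with the additional $\epsilon_i$ set to zero. Compare the coefficients of $s_\alpha(\epsilon)$. ∎

For $0\le i<n\le j\le M$, let $P_{ij}^z$ be obtained from the wedge $P^z_\varnothing$ by replacing $e_i$ with $e_j$. It equals $(-1)^{n-1-i}P^z_\alpha$ for the hook $\alpha=(j-n+1,1^{n-1-i})$, which has size $j-i$. Then

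$$\sum_lf(x_l)-\mathbb E\sum_lf(x_l)=\sum_{i<n\le j}f(J)_{ij}P_{ij}^z.\tag{5}$$

For $1\le d\le\sqrt L$, define the unit vectors

$$Y_d(z)=d^{-1/2}\sum_{i<n\le j,\ j-i=d}P_{ij}^z.$$

In particular $S_z=\sqrt{qnt}\,Y_1(z)$.

Let $\rho(z,z')$ be the smaller of $r(z)/r(z')$ and its reciprocal. By (4), for $|\alpha|\le\sqrt L$ we have $\sigma_\alpha=\rho^{|\alpha|}(1+O(|\alpha|^2/L))$. So if $z,z'$ are comparable under $\preceq$,

$$\|\mathbb E[Y_d(z')\mid\lambda_z]-\rho(z,z')^dY_d(z)\|_2\le Cd^2/L.\tag{6}$$

For $d=1$ there is no error, and $\mathbb E[S_uS_v]=qn_vt_u$ when $u\preceq v$.

### Monotonicity

"Increasing" refers to the coordinatewise order on partitions. All observables involve finitely many rows.

**Lemma 5.** (a) Let $g$ be an increasing function of the configuration at time $t$. Let $F$ be an increasing function of the configurations at times $\ge t$, and let $\mathcal A$ be generated by finitely many rows at time $t$. Then $\mathbb E[g\mid\mathcal A]$ is increasing, and

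$$\mathcal B(F,g):=\operatorname{Cov}(F,g-\mathbb E[g\mid\mathcal A])\ge0.$$

If $F\pm F'$ and $g\pm g'$ are all increasing in the same senses, then $|\mathcal B(F',g')|\le\mathcal B(F,g)$.

(b) Let $w=(n,t)$, $u=(n_u,t)$, $v=(n,t_v)$ and $z'=(n',t')$, where $n\le n_u\le n'$ and $t\le t_v\le t'$. Then

$$\mathbb E\big[S_{z'}(S_w-\mathbb E[S_w\mid\lambda_u,\lambda_v])\big]\ge0.$$

*Proof.* (a) Interlacing arrays with a given number of levels form a distributive lattice. Their law at time $t$ is proportional to $\mathrm{Van}(x)\prod\mathrm b_p(x_i)$, where $x$ is the top row. This weight is log-supermodular, because $\partial_i\partial_j\log(x_i-x_j)>0$.

By [FKG, Ho], its conditional laws given $\mathcal A$ are positively associated and stochastically increasing in the conditioning. Rule (1) is monotone, so the conditional expectation of $F$ given the time-$t$ array is increasing. This proves the first two claims.

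For the last claim, which is Newman's argument [Ne], add the inequalities for $(F+F',g+g')$ and $(F-F',g-g')$. Then repeat with $g'$ replaced by $-g'$.

(b) Consider the space-like path from $(n',t)$ through $w$ to $(n,t')$. By (1), $\lambda_{z'}$ is an increasing function of the partitions on this path and of the coins with level $>n$ and time $\ge t$. These coins are independent of the path. Thus the conditional expectation of $S_{z'}$ given the path is increasing.

Now condition on the part of the path that is not strictly between $u$ and $v$. By (2), the remaining partitions have a law that depends only on $\lambda_u,\lambda_v$. It is proportional to $(q/p)^{|\lambda_w|}$ on the distributive lattice defined by the strip conditions. Apply FKG. ∎

### A reflection

**Lemma 6.** The map $y=(x,n,t)\mapsto y^\sharp=(n,x,t+p(n-x))$ preserves the joint law of $H$ on the liquid cone, and it preserves $G$. For admissible points,

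$$\big||\Omega(y)|-|\Omega(y')|\big|+\big||\Omega(y^\sharp)|-|\Omega(y'^\sharp)|\big|\ge c\,|\Omega(y)-\Omega(y')|.$$

*Proof.* The map preserves $T=n+t/p$. For $i,j,l\ge1$, call the cube $(i,j,l)$ present at step $T$ if $T\ge n$ and $\lambda_i^n(p(T-n))\ge j$, where $n=i+l-1$. Regard cubes with $l=0$ as absent, and cubes with $i=0$ or $j=0$ as present once $T\ge l$.

Rule (1) says that an absent cube appears at the next step in exactly two situations:

- $(i,j,l-1)$ is present;
- both $(i-1,j,l)$ and $(i,j-1,l)$ are present, and an independent coin succeeds.

This rule is symmetric in $i$ and $j$. Moreover,

$$h(y)=(n-x)_+ +\#\{1\le l\le\min(n,x):(n+1-l,\,x+1-l,\,l)\text{ is present at step }T\}.$$

The invariance of $H$ follows.

A direct computation gives $t^\sharp=t|q+p\Omega|^2/q$ and $\overline{\Omega(y^\sharp)}=q(1-\Omega)/(q+p\Omega)$. This is an anticonformal automorphism of $\mathbb H$, so it preserves $G$.

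Finally, $n/(t+pn)=|\Omega|^2/(q+p|\Omega|^2)$, and $x/(t+pn)$ is the same function of $|\Omega(y^\sharp)|$. These two ratios determine $\Omega$, with Lipschitz dependence on compact sets. ∎

## 3. Estimates at a fixed time

Put $\hat J=(J-t-qn)/\sqrt{qnt}$, extended by zero to $\ell^2(\mathbb Z)$. Following the idea of Breuer and Duits [BD], we compare it with the free operator $J_0e_j=e_{j-1}+e_{j+1}$. Note that

$$f(J_0)_{ij}=f_{j-i},\qquad f_d=\frac1{2\pi}\int_{-\pi}^\pi f(2\cos\vartheta)\cos(d\vartheta)\,d\vartheta.$$

For smooth $f$ with compactly supported derivative, set $[f]=\int|\widehat{f'}(\xi)|(1+|\xi|)^2d\xi$.

**Lemma 7.** There is $\varepsilon>0$ such that the following hold for every admissible $y=(x,n,t)$.

(a) $\varphi_j(x')^2\le C/L$ whenever $|j-n|,|x'-x|\le\varepsilon L$.

(b) $\|H(y)\|_j\le C_j\sqrt{\log L}$ for every $j\ge1$.

(c) $\sum_{i<n\le j}|f(\hat J)_{ij}-f_{j-i}|^2\le C[f]^2/L^2$.

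(d) If $i<n\le j$ and $d=j-i\le\varepsilon L$, then $\mathbb E[H(y)P^z_{ij}]=\dfrac{\sin d\theta}{\pi d}+O(L^{-1/4})$.

*Proof.* (a) In the stated range, the recurrence at $x'$ reads

$$\varphi_{j+1}=s_j\varphi_j-(1+O(1/L))\varphi_{j-1},$$

with $|s_j|\le2-c$ and $s_{j+1}-s_j=O(1/L)$. The quantity $\varphi_j^2+\varphi_{j-1}^2-s_j\varphi_j\varphi_{j-1}$ is comparable to $\varphi_j^2+\varphi_{j-1}^2$, and it changes by a factor $1+O(1/L)$ at each step. Its values over the range are therefore comparable. Now use $\sum_j\varphi_j(x')^2=1$.

(b) The row is determinantal with the projection kernel $\mathsf K(x',x'')=\sum_{j<n}\varphi_j(x')\varphi_j(x'')$. Thus $h(y)$ is distributed as a sum of independent Bernoulli variables [HKPV], and it suffices to bound

$$\operatorname{Var}h(y)=\sum_{x'<x\le x''}\mathsf K(x',x'')^2.$$

The Christoffel–Darboux formula gives

$$\mathsf K(x',x'')=\sqrt{qnt}\,\frac{\varphi_n(x')\varphi_{n-1}(x'')-\varphi_{n-1}(x')\varphi_n(x'')}{x'-x''}.$$

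Pairs with $x''-x'\le\varepsilon L$ contribute $O(\log L)$ by (a). The others contribute $O(1)$ by normalization.

(c) By (3), the entries in column $j$ of $\hat J-J_0$ are $O((1+|j-n|)/L)$ for all $j\in\mathbb Z$. For $j\in\{n-1,n\}$, the vector $e^{i\xi J_0}e_j$ has norm $O(1+|\xi|)$ after multiplication by the weight $1+|\cdot-n|$. Duhamel's formula gives

$$\|(e^{i\xi\hat J}-e^{i\xi J_0})e_j\|\le C(1+|\xi|)^2/L.$$

Let $\Pi$ be the projection onto the indices below $n$. Since $\hat J_{n-1,n}=1$, we have $[\Pi,\hat J]=[\Pi,J_0]=e_{n-1}e_n^*-e_ne_{n-1}^*$. Compare

$$[\Pi,e^{i\xi\hat J}]=i\int_0^\xi e^{is\hat J}[\Pi,\hat J]e^{i(\xi-s)\hat J}ds$$

with the same formula for $J_0$. The Hilbert–Schmidt norm of the difference is at most $C|\xi|(1+|\xi|)^2/L$. Integrate against $\widehat{f'}(\xi)/(i\xi)$.

(d) Smooth the indicator of $[2\cos\theta,\infty)$ over an interval of width $L^{-1/4}$, so that $[f]\le CL^{3/4}$. By (a), this changes the matrix entry in (5) by $O(L^{-1/4})$. Also $f_d=\sin(d\theta)/(\pi d)+O(L^{-1/4})$. Apply (c). ∎

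Let $T_d$ be the Chebyshev polynomial. Let $f^{(d)}$ be a smooth cutoff of $2T_d(s/2)/\sqrt d$ that agrees with it for $|s|\le2+d^{-2}$ and vanishes for $|s|\ge2+2d^{-2}$. We can arrange that its first four derivatives are $O(d^C)$. By (5) and Lemma 7(c),

$$\|X_{f^{(d)}}(z)-Y_d(z)\|_2\le Cd^C/L.\tag{7}$$

Write $Z_d(z)$ for the statistic $X_f(z)$ with $f(s)=2T_d(s/2)/\sqrt d$, without the cutoff.

**Lemma 8.** Let $D\le L^{1/4}$. For $d\le D$ we have $\|Z_d(z)-Y_d(z)\|_2\le CD^C/L$. For fixed $\ell$, rows $z_1,\dots,z_\ell$ at a common time, and $d_1,\dots,d_\ell\le D$,

$$\mathbb E\prod_iZ_{d_i}(z_i)=\sum_{\text{pairings}}\prod_{\{i,j\}}\delta_{d_id_j}\,\rho(z_i,z_j)^{d_i}+O(D^{C_\ell}/L).$$

*Proof.* The matrix $T_d(\hat J/2)$ has bandwidth $d$. So the action of $Z_d$ on the $P_\alpha$ with $|\alpha|\le\ell D$ involves only entries of $\hat J$ within $O(D)$ of the index $n$.

Replace all other entries by those of $J_0$. The resulting matrix $J'$ satisfies $\|J'-J_0\|\le CD/L\le d^{-2}$. The polynomial therefore agrees with $f^{(d)}$ on its spectrum, and

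$$\|f^{(d)}(J')-f^{(d)}(J_0)\|\le C[f^{(d)}]\,\|J'-J_0\|\le CD^C/L.$$

The operator $\sqrt d\,f^{(d)}(J_0)$ is the sum of the shifts by $d$ and $-d$. Identify $P_\alpha$ with the Schur function $s_\alpha$. By the Murnaghan–Nakayama rule, the relevant matrix entries of $Z_d$ are, up to $O(D^C/L)$, those of

$$d^{-1/2}(\mathsf p_d+\mathsf p_d^\perp).$$

Here $\mathsf p_d$ is multiplication by the $d$th power sum and $\mathsf p_d^\perp$ is its adjoint. Each relevant row and column has $O(D^C)$ nonzero entries. Applying this to $P_\varnothing$ proves the first claim.

For the second, order the rows by level. By the Markov property and Lemma 4, the moment is the $(\varnothing,\varnothing)$ entry of a product of these matrices, separated by diagonal matrices with entries $\sigma_\alpha=\rho^{|\alpha|}+O(D^2/L)$. Only partitions of size at most $\ell D$ contribute. The relation $[\mathsf p_d^\perp,\mathsf p_e]=d\,\delta_{de}$ now gives the stated Wick sum. ∎

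## 4. Conditioning on two corners of a box

**Lemma 9.** Let $u\preceq v$. There are functions $A,B,B'$ of $(\lambda_u,\lambda_v)$ such that

$$\mathbb E[S_w\mid\lambda_u,\lambda_v]=A+Bn_w+B't_w\qquad\text{for all }u\preceq w\preceq v.$$

At a fixed time, this is the linearity used by Wilson [W] for lozenge tilings.

*Proof.* The products $P_\alpha^uP_\beta^v$ with $\alpha\in I_u$, $\beta\in I_v$ span all functions of $(\lambda_u,\lambda_v)$. By the Markov property,

$$\mathbb E[P_\alpha^uS_wP_\beta^v]=\sigma_\alpha(u,w)\,\sigma_\beta(w,v)\,\mathbb E[P_\alpha^wS_wP_\beta^w].$$

By (3) and (4), this equals

$$\begin{cases}(q-p)|\alpha|\,\sigma_\alpha(u,v),&\alpha=\beta,\\[2pt] \sigma_\beta(u,v)\sqrt{\dfrac{q(t_u-p\kappa)}{n_u+\kappa}}\;(n_w+\kappa),&\alpha=\beta+\square,\\[8pt] \sigma_\alpha(u,v)\sqrt{\dfrac{q(n_v+\kappa)}{t_v-p\kappa}}\;(t_w-p\kappa),&\beta=\alpha+\square,\end{cases}\tag{8}$$

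and it is zero otherwise. Here $\kappa$ is the content of $\square$. The formulas remain valid if the larger partition is not in $I_w$, since the last factor then vanishes. Every expression in (8) is affine in $w$. ∎

The main estimate says that the intercept $A$ is much smaller than $L$, the order of magnitude of $S_w$. Set

$$\delta=p\lceil1/p\rceil\in[1,2],\qquad k=\lfloor L^{19/20}\rfloor.$$

**Proposition 10.** For $u=(n+k,t)$ and $v=(n,t+k\delta)$,

$$\|A\|_1\le CL^{11/12},\qquad\|A\|_2\le CL^{3/2}.$$

*Proof.* Join $u$ to $v$ by the staircase $u_0,w_1,u_1,\dots,w_k,u_k$, where $u_j=(n+k-j,t+j\delta)$ and $w_j=u_j-(0,\delta)$. Put

$$R_j=L^{-3/2}\Big(S_{w_j}-n_{w_j}(S_{u_{j-1}}-S_{w_j})-\frac{t_{w_j}}\delta(S_{u_j}-S_{w_j})\Big).$$

The expression in parentheses extrapolates an affine function to the origin. Hence $\mathbb E[R_j\mid\lambda_u,\lambda_v]=L^{-3/2}A$ for every $j$. The binomial laws in Section 2 give $\|R_j\|_2\le C$, which proves the second bound.

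For the first, consider the polynomial

$$\Phi(s)=\mathbb E\Big[\operatorname{sgn}(A)\prod_{j=1}^k(1+sR_j)\Big],\qquad\text{for which}\quad\Phi'(0)=kL^{-3/2}\|A\|_1.$$

We bound $\Phi$ crudely on a complex disc and sharply on a real interval.

*Step 1: complex $s$.* Define the matrices

$$Q_j(\alpha,\beta)=\mathbb E[P_\alpha^{u_{j-1}}(1+sR_j)P_\beta^{u_j}].$$

Their constant part is diagonal, with entries $\sigma_\alpha(u_{j-1},u_j)$. Since $t_{u_j}-p\kappa\le CL$ and $\delta\ge1$, formula (4) gives $\sigma_\alpha(u_{j-1},u_j)\le e^{-2c_1|\alpha|/L}$ for some $c_1>0$.

The coefficient of $s$ is $L^{-3/2}$ times (8) for the pair $(u_{j-1},u_j)$, evaluated at $n_w=t_w=0$. For this pair, the denominators in (8) are at least one. In the third case this holds because $\kappa\le\alpha_1\le t_{u_{j-1}}/p$. Each off-diagonal coefficient is therefore at most $C|\kappa|L^{-1}e^{-2c_1|\alpha|/L}$ in absolute value.

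The sum of $|\kappa|$ over the addable and removable boxes of $\alpha$ is at most $4|\alpha|$. So row $\alpha$ of the coefficient of $s$ has $\ell^1$ norm at most

$$C\,\frac{|\alpha|}L\,e^{-2c_1|\alpha|/L}.\tag{9}$$

Let $E_i(\alpha)=e^{-c_1i|\alpha|/L}$ for $0\le i\le k$. Each $Q_j$ changes the size of a partition by at most one, and $k\le L$. Hence

$$\sum_\beta|Q_j(\alpha,\beta)|E_i(\beta)\le E_i(\alpha)\,e^{-2c_1|\alpha|/L}\Big(1+\frac{C|s||\alpha|}L\Big)\le E_{i+1}(\alpha),$$

provided that $|s|\le s_1$ for a small constant $s_1$.

Expand $\operatorname{sgn}A$ in the basis $P^u_\alpha P^v_\beta$, which is orthonormal for the product measure $\pi_u\otimes\pi_v$. (Set $A=0$ on pairs of probability zero.) All coefficients have modulus at most one. By the Markov property and Euler's generating function for partitions,

$$|\Phi(s)|\le\sum_{\alpha,\beta}|(Q_1\cdots Q_k)(\alpha,\beta)|\le\sum_\alpha e^{-c_1k|\alpha|/L}\le e^{CL/k}\qquad(|s|\le s_1).\tag{10}$$

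*Step 2: real $s$.* Taking $\alpha=\varnothing$ in (9) shows that $\mathbb E[R_j\mid\lambda_{u_{j-1}}]=0$. Therefore $\mathbb E\prod_j(1+sR_j)=1$.

Each $R_j$ is a sum of three terms: $L^{-3/2}S_{w_j}$, a level increment, and a time increment. Each increment term is $O(L^{-1/2})$ times a centered binomial variable of variance $O(L)$. Thus

$$\mathbb P(|R_j|>b)\le Ce^{-cb^2}\qquad(0\le b\le\sqrt L).$$

The level increments are mutually independent, and so are the time increments. For $0\le s\le1$, each increment term $V$ satisfies $\mathbb Ee^{6s|V|}\le e^{Cs}$. By convexity,

$$\mathbb E\exp\Big(6sL^{-3/2}\sum_j|S_{w_j}|\Big)\le\max_j\mathbb E\exp\big(6skL^{-3/2}|S_{w_j}|\big)\le2e^{Cs^2k^2/L}.$$

Hölder's inequality applied to the three families gives $\mathbb E\exp(2s\sum_j|R_j|)\le Ce^{Csk}$.

Let $s_0=\varepsilon k^{-1/3}$, where $\varepsilon$ is a small constant. For real $|s|\le s_0$, the product can be negative only if some $|R_j|>1/s_0$. By Cauchy–Schwarz,

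$$|\Phi(s)|\le\mathbb E\prod_j|1+sR_j|\le1+C\big(k\,e^{Cs_0k-c/s_0^2}\big)^{1/2}\le2.\tag{11}$$

*Step 3: the derivative.* By (10) and Cauchy's estimates, truncating $\Phi$ at degree $\lceil C'L/k\rceil$ changes it by at most one on $|s|\le s_1/2$, if $C'$ is large enough. By (11), the truncation is bounded by three on $[-s_0,s_0]$. Bernstein's inequality for polynomials gives

$$|\Phi'(0)|\le\frac{CL}{ks_0}\le CLk^{-2/3}.$$

Thus $\|A\|_1\le CL^{5/2}k^{-5/3}\le CL^{11/12}$. ∎

## 5. Slow decorrelation

**Proposition 11.** If $z\sim z'$, then $\|Y_1(z)-Y_1(z')\|_2^2\le CL^{-1/40}$.

*Proof.* Assume $t\le t'$, and consider the grid $z'-(k\mathbb Z_{\ge0}\times k\delta\mathbb Z_{\ge0})$. Choose a grid point $z_0$ within $O(k)$ of $z$. Applying (6) once in each coordinate direction gives $\|Y_1(z)-Y_1(z_0)\|_2^2\le Ck/L$. It therefore suffices to treat $z_0$.

Let $w=(n_w,t_w)\ge z_0$ be a grid point with $n_w<n'$ and $t_w<t'$. Put $u=w+(k,0)$ and $v=w+(0,k\delta)$. Define

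$$\gamma=\Big(1+\frac{n_w}k+\frac{t_w}{k\delta}\Big)^{-1}=O(k/L),\qquad\omega_1=\frac{\gamma n_w}k,\qquad\omega_2=\frac{\gamma t_w}{k\delta}.$$

Then $w=\omega_1u+\omega_2v$ as vectors, and $\omega_1+\omega_2=1-\gamma$. By Lemma 9,

$$\mathbb E[S_w\mid\lambda_u,\lambda_v]=\omega_1S_u+\omega_2S_v+\gamma A.$$

Truncating the centered binomial $S_{z'}$ at $L^{31/30}$ and using Proposition 10, we get $|\mathbb E[S_{z'}A]|\le CL^{39/20}$.

Set $\chi(w)=\mathbb E[S_{z'}S_w]/t_w$. Lemma 5(b) yields

$$\chi(w)\ge\omega_1\chi(u)+\omega_2\frac{t_v}{t_w}\chi(v)-C\,\frac kL\,L^{19/20}.\tag{12}$$

The two coefficients in (12) sum to one. Use them as transition probabilities for a random walk started at $z_0$ and stopped when $n_w=n'$ or $t_w=t'$. The walk takes $O(L/k)$ steps.

Because $w=\omega_1u+\omega_2v$, the slope $\zeta=n_w/t_w$ is a martingale. Its increments are $O(k/L)$. At the stopping time we therefore have

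$$\mathbb E|\zeta-n'/t'|\le C\sqrt{k/L}\le CL^{-1/40}.$$

The final row of the walk is comparable with $z'$ under $\preceq$. So its covariance with $z'$ is known exactly: $\chi=qt'\min(\zeta,n'/t')$. Iterating (12) gives $\chi(z_0)\ge qn'-CL^{39/40}$. Finally,

$$\mathbb E[Y_1(z')Y_1(z_0)]=\frac{\chi(z_0)}{qn'}\cdot\frac{r(z')}{r(z_0)}\ge1-CL^{-1/40}.\qquad∎$$

**Proposition 12.** If $z\sim z'$ and $d\le\sqrt L$, then

$$\|Y_d(z)-Y_d(z')\|_2\le Cd^CL^{-1/80}.\tag{13}$$

Consequently, for **any** two admissible rows,

$$\|\mathbb E[Y_d(z')\mid\lambda_z]-\rho(z,z')^dY_d(z)\|_2\le Cd^CL^{-1/80}.\tag{14}$$

*Proof.* Divide the ray into $O(d)$ pieces and use the triangle inequality. Rounding levels costs $O(d/\sqrt L)$ by (6). We may thus assume that $n\le n'$ and $t\le t'\le(1+1/d)t$.

Put $u=(n',t)$, so that $u\preceq z$ and $u\preceq z'$. With $\rho=\rho(u,z)$ we have $\rho(u,z')=\rho+O(1/L)$ and $\rho^d\ge c$.

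Use the form $\mathcal B$ of Lemma 5(a) with $\mathcal A=\sigma(\lambda_z)$. By (6),

$$\mathcal B(Y_d(z'),Y_d(u))=\rho^d\big(1-\mathbb E[Y_d(z')Y_d(z)]\big)+O(d^2/L).\tag{15}$$

The same identity for the first mode, together with Proposition 11, gives $\mathcal B(Y_1(z'),Y_1(u))\le CL^{-1/40}$.

The function $f^{(d)}$ has Lipschitz constant at most $Cd^C$. So on each row, both functions $Cd^CY_1\pm X_{f^{(d)}}$ are increasing. Lemma 5(a) gives

$$|\mathcal B(X_{f^{(d)}}(z'),X_{f^{(d)}}(u))|\le Cd^CL^{-1/40}.$$

Combining this with (7) and (15) proves (13). For (14), use (13) to move $z'$ along its ray to the time of $z$, and apply (6). ∎

*Proof of Theorem 2(a).* By (5) and Lemma 7(c),

$$\Big\|X_f(z)-\sum_{d\le D}\sqrt d\,f_dY_d(z)\Big\|_2\le C_f(1/D+1/L).$$

Take $D$ to be a small power of $L$ and use (13). ∎

## 6. The pointwise covariance

For $y=(x,z)$ and an integer $|m|\le cL$, put

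$$z_m=(n+m,t),\qquad U_m(y)=\mathbb E[H(y)\mid\lambda_{z_m}].$$

Then $U_0=H$, and each $U_m$ is increasing by Lemma 5(a). At admissible points, $U_m$ satisfies the moment bounds of Lemma 7(b).

For $0\le\rho<1$, define

$$\Gamma(\theta,\theta',\rho)=\sum_{d\ge1}\frac{\rho^d\sin d\theta\,\sin d\theta'}{\pi^2d}=\frac1{2\pi^2}\log\left|\frac{1-\rho e^{i(\theta+\theta')}}{1-\rho e^{i(\theta-\theta')}}\right|.$$

We use the last expression also for $\rho=1$. Then $G(\Omega(y),\Omega(y'))=\Gamma(\theta,\theta',\rho(z,z'))$.

**Lemma 13.** Let $y,y'$ be admissible.

(a) For $m\neq0$, $\|U_m(x+1,z)-U_m(x,z)\|_2\le C/|m|$.

(b) Let $a>0$ be sufficiently small, let $|m|\ge\lfloor L^{1-a}\rfloor$, and put $D=\lfloor L^{2a}\rfloor$. Then

$$\Big\|U_m(y)-\sum_{d\le D}\frac{\sin d\theta}{\pi\sqrt d}\,\rho(z,z_m)^d\,Y_d(z_m)\Big\|_2\le CL^{-1/5}.\tag{16}$$

Moreover, for every $|m'|\le cL$, including $m'=0$,

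$$\mathbb E[U_m(y)U_{m'}(y')]=\Gamma\big(\theta,\theta',\ \rho(z,z_m)\rho(z_m,z'_{m'})\rho(z'_{m'},z')\big)+O(L^{-1/100}).\tag{17}$$

*Proof.* By (4), conditioning on $\lambda_{z_m}$ multiplies the coefficient of a hook of size $d$ by a factor of at most $\exp(-c|m|\min(d,L)/L)$.

(a) Apply (5) to the indicator of the site $x$. The coefficients are $\varphi_i(x)\varphi_j(x)$, and their squares sum to at most one. By Lemma 7(a), the squared norm in question is at most

$$CL^{-2}\sum_{d\le\varepsilon L}d\,e^{-c|m|d/L}+e^{-c|m|}\le C/m^2.$$

(b) Hooks of size greater than $D$ contribute at most $e^{-cL^a}\|H(y)\|_2$. There are at most $D^2$ other hooks. For these, use Lemma 7(d) and $\sigma_\alpha=\rho^{|\alpha|}+O(D^2/L)$. This proves (16).

The same two estimates give, for $d\le D$,

$$\mathbb E[U_{m'}(y')Y_d(z'_{m'})]=\frac{\sin d\theta'}{\pi\sqrt d}\,\rho(z',z'_{m'})^d+O(D^CL^{-1/4}).$$

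Combine this with (14) and (16). The total error is $O(D^CL^{-1/80}\sqrt{\log L})$, and the tail of the series for $\Gamma$ is negligible. For small $a$ this proves (17). ∎

It remains to remove the smoothing. We show that the resulting error is nonnegative at every site of a row and has a small sum over the row. Lemma 13(a) then prevents it from concentrating at one site.

**Proposition 14.** There is $b_0>0$ such that, for admissible $y,y'$ with $|\Omega(y)-\Omega(y')|\ge L^{-b_0}$,

$$\mathbb E[H(y)H(y')]=G(\Omega(y),\Omega(y'))+O(L^{-1/500}).$$

*Proof.* Fix $a\le1/200$ small enough for Lemma 13. Put $b_0=a/2$, $m_*=\lfloor L^{1-a}\rfloor$ and $\eta=L^{-1/400}$.

By Lemma 6 we may assume that $|r(z)-r(z')|\ge cL^{-a/2}$. After this reduction, label the points so that $t\le t'$. Suppose first that $r(z')>r(z)$. Then $r(j,t)<r(z')$ whenever $|j-n|\le2m_*$.

Let $F=H(y')$ and $\psi(j)=\mathbb E[FS_{(j,t)}]$. By Lemma 9, the conditional expectation of $S_{(j,t)}$ given the two neighbouring rows is $\frac12(S_{(j-1,t)}+S_{(j+1,t)})$. Hence $\psi$ is concave, by Lemma 5(a).

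Apply (14) with $d=1$, conditioning on $\lambda_{z'}$. Since $\sqrt{qjt}\,r(j,t)=qj$, there is a number $B$ independent of $j$ such that

$$\psi(j)=Bj+O(L^{99/100})\qquad(|j-n|\le2m_*).$$

By concavity, the increments of $\psi(j)-Bj$ for $|j-n|\le m_*$ are $O(L^{99/100}/m_*)=O(\eta^2)$.

For $0\le m\le m_*$ and any site $x'$, define

$$\Delta_m(x')=\mathbb E\big[F\,(H(x',z)-U_m(x',z))\big].$$

By Lemma 5(a), $\Delta_m\ge0$. Since $\sum_{x'\ge1}H(x',z)=S_z$, we also have

$$\sum_{x'\ge1}\Delta_m(x')=\psi(n)-\frac n{n+m}\psi(n+m)\le Cm\eta^2.\tag{18}$$

In particular, $\Delta_{m_0}(x)\le C\eta$ for $m_0=\lceil1/\eta\rceil$.

Now let $m_0\le m\le m'\le\min(2m,m_*)$. We have $\Delta_{m'}-\Delta_m=\mathbb E[F(U_m-U_{m'})]$. By Lemma 13(a), this function of the site has increments $O(\sqrt{\log L}/m)$ near $x$. Averaging over $\ell=\lceil\eta m\rceil$ consecutive sites and using (18), we obtain

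$$\Delta_{m'}(x)-\Delta_m(x)\le\frac1\ell\sum_{x'}\Delta_{m'}(x')+\frac{C\ell\sqrt{\log L}}m\le C\eta\sqrt{\log L}.$$

Summing over $O(\log L)$ dyadic scales gives $0\le\Delta_{m_*}(x)\le C\eta(\log L)^{3/2}$.

The radius $r(z_{m_*})$ lies between $r(z)$ and $r(z')$. So (17) gives $\mathbb E[FU_{m_*}(y)]=G(\Omega(y),\Omega(y'))+O(L^{-1/100})$, which proves the claim in this case.

If $r(z')<r(z)$, use negative $m$. Now (14) shows that $\psi$ is constant up to $O(L^{99/100})$. The sum in (18) becomes $\psi(n)-\psi(n+m)=O(|m|\eta^2)$, and the rest of the proof is unchanged. ∎

*Proof of Theorem 2(b).* Assume $t\le t'$ and take $m=\lfloor L^{1-a}\rfloor$. By Lemma 5(a) and (17),

$$\mathbb E[H(y')H(y)]\ge\mathbb E[H(y')U_m(y)]\ge\frac a{2\pi^2}\log L-C.$$

Both variances are $O(\log L)$ by Lemma 7(b). ∎

## 7. All moments

*Proof of Theorem 1.* Fix $N$, and choose $a\le\min(b_0,1/500)$ sufficiently small in terms of $N$. Assume that the points $\Omega_i=\Omega(y_i)$ are separated by at least $L^{-a/2}$. Order the points so that $t_1\le\dots\le t_N$, and put $m=\lfloor L^{1-a}\rfloor$.

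Let $y_i^*$ be the point $(t_N/t_i)y_i$, with its first two coordinates rounded. Put

$$m_i=\lfloor mt_N/t_i\rfloor,\qquad V_i=U_{m_i}(y_i^*).$$

Each $V_i$ is an increasing function of the configuration at the final time $t_N$. By (13) and (16),

$$\|U_m(y_i)-V_i\|_2\le CL^{-1/100}.\tag{19}$$

*Step 1: pairwise errors.* Let $j\ne i$, and let $F$ be either $H(y_j)$ or $V_j$. By Proposition 14 and (17), both $\mathbb E[FH(y_i)]$ and $\mathbb E[FU_m(y_i)]$ equal $G(\Omega_i,\Omega_j)+O(L^{-a/2})$. Indeed, smoothing and rounding change the arguments of $\Gamma$ by $O(L^{-a})$, while its derivatives there are $O(L^{a/2})$. Hence

$$\mathbb E\big[F\,(H(y_i)-U_m(y_i))\big]\le CL^{-a/2}.\tag{20}$$

*Step 2: replacing the factors.* We replace $H(y_i)$ by $V_i$ successively for $i=1,\dots,N$. At step $i$, the other factors are $F_j=V_j$ for $j<i$ and $F_j=H(y_j)$ for $j>i$. All of them are increasing functions of configurations at times $\ge t_i$.

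Clip each $F_j$ to the interval $[-L^{a/(4N)},L^{a/(4N)}]$, and let $\Psi$ be the product of the clipped variables. By Lemma 7(b), $\|\Psi-\prod_{j\ne i}F_j\|_2$ is smaller than any power of $L$.

Both functions $L^{a/4}\sum_{j\ne i}F_j\pm\Psi$ are increasing. By Lemma 5(a) and (20),

$$\big|\mathbb E[\Psi\,(H(y_i)-U_m(y_i))]\big|\le CL^{-a/4}.$$

By (19) and Hölder's inequality, we may then replace $U_m(y_i)$ by $V_i$. After $N$ steps,

$$\mathbb E\prod_iH(y_i)=\mathbb E\prod_iV_i+O(L^{-a/4}).$$

*Step 3: a single time.* Let $W_i$ be the expansion (16) of $V_i$, with each $Y_d$ replaced by $Z_d$. For small $a$, Lemma 8 gives $\|V_i-W_i\|_2\le CL^{-1/5}$ and $\|W_i\|_{2N}\le C\sqrt{\log L}$. Hölder's inequality therefore allows us to replace $\prod V_i$ by $\prod W_i$.

By Lemma 8 again, $\mathbb E\prod W_i$ is a Wick sum up to $O(L^{-1/2})$. Its pair terms are the series for $\Gamma$ in (17), with negligible tails removed. As in Step 1, they equal $G(\Omega_i,\Omega_j)+O(L^{-a/2})$. Since $G(\Omega_i,\Omega_j)=O(\log L)$, the theorem follows with $c=a/4$. ∎

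*Proof of Corollary 3.* Write the $N$th moment as an integral against $\mu^{\otimes N}$. The tuples in which two $\Omega$-values lie within $2L^{-c}$ of each other have mass $O(L^{-c\gamma})$ under $|\mu|^{\otimes N}$. On these tuples the integrand is $O((\log L)^{N/2})$, by Lemma 7(b).

Theorem 1 applies to all other tuples, and the hypothesis on $\mu$ makes the Wick sum integrable. So all moments converge to the Gaussian moments. Joint convergence follows by taking linear combinations of measures. ∎
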